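\documentclass{amsart}

\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{corA}[thmA]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Qu}[Thm]{Question}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cI}{\mathcal{I}}
\DeclareMathOperator{\scl}{\mathbf{scl}}
\DeclareMathOperator{\rl}{\mathbf{rl}}
\DeclareMathOperator{\srl}{\mathbf{srl}}
\DeclareMathOperator{\stl}{\mathbf{stl}}
\DeclareMathOperator{\Pc}{Pc}

\begin{document}

\title{Spectral gaps for stable lengths in Coxeter groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in a Coxeter group of rank $n$, the reflection length of the powers of an element either never exceeds $3n$, or grows at a rate of at least $10^{-8}/n$. This follows from a spectral gap of the same size for stable commutator length, for which the order $1/n$ is optimal. In right angled Coxeter groups we show that the growth rate is zero or at least $1/84$, whatever the rank.
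\end{abstract}

\maketitle

\section*{Introduction}

Every element $w$ of a Coxeter group $W$ is a product of reflections, and the least number of factors needed is its \emph{reflection length} $\rl(w)$. This function is bounded when $W$ is finite or affine \cite{Carter, MP}, and unbounded as soon as $W$ has a component of indefinite type \cite{Duszenko}. Following work on powers of Coxeter elements \cite{DP, Lotz}, Fournier-Facio, Lotz and Marquis \cite[Theorem~A]{FLM} proved that $\rl(w^k)$ is either bounded or grows linearly in $k$. They also showed how to tell the two cases apart, using the \emph{straight part} of $w$ (Subsection \ref{ss straight}).

The growth rate is the \emph{stable reflection length} $\srl(w)$. Their theorem gives no lower bound for it, and they ask whether its positive values stay away from zero in each Coxeter group \cite[Question~1.17]{FLM}. They also record that the corresponding problem for stable commutator length $\scl$ is open. Our main result settles both problems, with an explicit constant that does not depend on the labels of the Coxeter graph.

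\begin{thmA}
\label{thm main}
Let $W$ be a Coxeter group of rank $n$ and let $w \in W$. Let $P_1, \ldots, P_r$ be the irreducible components of the parabolic closure of $w$, and write $w = w_1 \cdots w_r$ with $w_i \in P_i$.
\begin{enumerate}
\item If the straight part of $w_i$ is a product of two involutions whenever $P_i$ is of indefinite type, then $\scl(w) = 0$ and $\rl(w^k) \leq 3n$ for all $k \geq 1$.
\item Otherwise, for all $k \geq 1$,
\[ \frac{\rl(w^k)}{k} \geq \srl(w) \geq 2\scl(w) \geq \frac{2 \cdot 10^{-8}}{n}. \]
Here $n$ may be replaced by the rank of any $P_i$ for which the condition in \emph{(1)} fails.
\end{enumerate}
\end{thmA}

A gap for $\scl$ was known in hyperbolic groups \cite{CalFuj}, and in right angled Coxeter groups \cite{CH}, with constants depending on the group. A uniform gap holds in hyperbolic $2$-orbifold groups \cite{CH26}. The closest result for general $W$ comes from recent work of Cashen, Chu and Tao \cite{CCT}, who construct a universal acylindrical action of $W$ on a hyperbolic space. Combined with the gap theorem of \cite{CalFuj}, this yields a gap for rank one elements, and hence a gap for $\srl$, with an unspecified constant depending on $W$. It gives no information on $\scl$ for the other elements. For these even positivity was in question \cite[Remark~1.14]{FLM}, \cite[Remark~1.10]{BGKM}, and Theorem \ref{thm main} decides it.

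\begin{corA}
\label{cor parabolic}
For every element $w$ of a Coxeter group $W$, we have $\scl_W(w) > 0$ if and only if $\srl_W(w) > 0$. If $w$ lies in a parabolic subgroup $W'$, then $\scl_W(w) > 0$ if and only if $\scl_{W'}(w) > 0$.
\end{corA}

We have not tried to optimise the constant $10^{-8}$. The dependence on the rank, however, is optimal for $\scl$, and also for stable torsion length $\stl$, which lies between $2\scl$ and $\srl$. A similar loss of uniformity was found for integral chains by Chen and Heuer \cite{CH}.

\begin{thmA}
\label{thm sharp}
Let $n \geq 7$ be odd, and let $W$ be a Coxeter group of indefinite type whose Coxeter graph is a cycle of length $n$. Then $W$ has a Coxeter element $w$ with
\[ 0 < 2\scl(w) \leq \stl(w) \leq \frac{24}{n-5}. \]
\end{thmA}

These examples can be chosen right angled. In that class, reflection length behaves differently from the other two lengths: its gap is uniform.

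\begin{thmA}
\label{thm racg}
For every element $w$ of a right angled Coxeter group, either $\srl(w) = 0$ or $\srl(w) \geq 1/84$.
\end{thmA}

We have not been able to decide whether $\srl$ has a uniform gap over all Coxeter groups (Question \ref{q uniform}).

To prove Theorem \ref{thm main}, we show that two walls crossed by the axis of $w$ are parallel once they are a certain multiple of $n$ periods apart. We then count translates of one such pair of walls. The counting follows the tradition of \cite{CapFuj, BBF} and is closest to that of Fern\'os, Forester and Tao \cite{FFT}. The uniform estimates that feed into it come from Perron--Frobenius theory, in the spirit of McMullen \cite{McMullen}.

\medskip

\paragraph{\bf Outline.} Section \ref{sec prelim} collects the results that we quote. Section \ref{sec nested} contains the estimates on walls. Theorem \ref{thm main}, Corollary \ref{cor parabolic} and Theorem \ref{thm sharp} are proved in Section \ref{sec scl}, and Theorem \ref{thm racg} in Section \ref{sec racg}.

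\section{Preliminaries}
\label{sec prelim}

\subsection{Coxeter groups}

Our general references are \cite{Davis, Krammer}. Let $(W,S)$ be a Coxeter system of finite \emph{rank} $|S|$, with word length $\ell$. Its Coxeter graph joins two generators when they do not commute. An irreducible Coxeter group is of \emph{indefinite type} if it is neither finite nor affine; its rank is then at least $3$. For $J \subseteq S$, let $W_J = \langle J \rangle$, and let $J^\perp$ be the set of elements of $S \setminus J$ that commute with all of $J$. Conjugates of the groups $W_J$ are \emph{parabolic}. Every subset $X$ of $W$ lies in a smallest parabolic subgroup $\Pc(X)$, which is finite if $\langle X \rangle$ is. A proper inclusion of parabolic subgroups increases the rank.

The group $W$ acts faithfully on the real vector space $V$ with basis $(\alpha_s)_{s \in S}$, preserving the form $B(\alpha_s, \alpha_t) = -\cos(\pi/m_{st})$. We write $v_s$ for the coordinates of $v \in V$, and compare vectors coordinatewise. The \emph{height} of $v$ is $\sum_s v_s$. The matrix $A = 2\,\mathrm{Id} - 2B$ is non-negative, and $A_{st} \geq 1$ on the edges of the Coxeter graph. A generator $s$ changes only the $s$-coordinate of a vector, and
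\begin{equation}
\label{eq game}
(sv)_s + v_s = (Av)_s.
\end{equation}
For a parabolic subgroup $P$, let $V_P$ be the span of its roots. Every root in $V_P$ is a root of $P$. We abbreviate $V_{W_J}$ to $V_J$.

A root $\beta$ defines the \emph{half-space} $H_\beta = \{ g \in W \mid g^{-1}\beta < 0 \}$. Thus $gH_\beta = H_{g\beta}$, and $H_{-\beta}$ is the complement $H_\beta^c$. Two half-spaces $X, Y$ \emph{cross} if the four sets $X \cap Y$, $X \cap Y^c$, $X^c \cap Y$, $X^c \cap Y^c$ are non-empty.

\begin{Lem}
\label{lem facts}
The following hold in every Coxeter system.
\begin{enumerate}
\item $H_\beta$ and $H_\gamma$ cross if and only if $|B(\beta,\gamma)| < 1$. One contains the other if and only if $B(\beta,\gamma) \geq 1$.
\item The non-zero coordinates of a positive root are at least $1$. Only finitely many positive roots have height below a given bound.
\item If $W_J$ is infinite and irreducible, its normaliser is $W_J \times W_{J^\perp}$.
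\item Let $W_J$ be irreducible and let $\rho$ be the spectral radius of the submatrix $A_J$. If $W_J$ is of indefinite type then $\rho \geq 2.006$, and otherwise $\rho \leq 2$.
\end{enumerate}
\end{Lem}

\begin{proof}
See \cite{BH} for (1), \cite[Proposition~2.1]{Brink} and \cite[\S 2]{HLR} for (2), and \cite{Deodhar} or \cite[\S 3.1]{Krammer} for (3). In (4), it is classical that $\rho > 2$ exactly in indefinite type. Passing to a double cover does not change $\rho$, so we may take the graph to be bipartite. The bipartite Coxeter element then has spectral radius $\lambda > 1$ with $\lambda + \lambda^{-1} + 2 = \rho^2$ \cite[\S 5]{McMullen}. By \cite[Theorem~1.1]{McMullen}, $\lambda$ is at least Lehmer's number $1.176\ldots$, and the bound follows.
\end{proof}

\subsection{Straight elements}
\label{ss straight}

An element $u$ is \emph{straight} if $\ell(u^k) = k\,\ell(u)$ for all $k \geq 1$. An element of a group is \emph{achiral} if one of its positive powers is conjugate to its own inverse, and \emph{chiral} otherwise.

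Let $W$ be irreducible of indefinite type and let $\Pc(w) = W$. The \emph{straight part} $w_\infty$ of $w$ was defined by Marquis \cite{Marquis}. It satisfies $w = a w_\infty$, where $a$ lies in a finite parabolic subgroup normalised by $w$. Apart from this, we only need the following.

\begin{Lem}[{\cite[Lemma~1.2 and Corollary~3.5]{FLM}}]
\label{lem FLM}
In this situation, $\Pc(w^k) = W$ for all $k \neq 0$. Moreover, $w$ is achiral if and only if $w_\infty$ is a product of two involutions, if and only if $\srl(w) = 0$.
\end{Lem}

The next fact is also known (compare \cite[\S 8]{Marquis}), and we recall the argument.

\begin{Lem}
\label{lem straighten}
In the same situation, after conjugating $w$, there are a straight element $u$ and $r \geq 1$ with $u^r = w^r$. In particular $\Pc(u) = W$.
\end{Lem}

\begin{proof}
Take an axis of $w$ in the Davis complex. A wall that does not contain the axis meets it at most once \cite[Lemma~3.4]{Noskov}. The reflections in the walls that contain it generate a finite group $F$, normalised by $w$. Choose a point $x$ of the axis on no other wall, and a chamber $C$ containing $x$. There is $u \in Fw$ such that no wall of $F$ separates $C$ from $uC$, and then none separates $C$ from $u^k C$. Since $u^k C$ contains $w^k x$, the walls separating $C$ from $u^kC$ are those that meet the axis transversally between $x$ and $w^k x$. Their number is proportional to $k$. So $u$ becomes straight when $C$ is conjugated to the fundamental chamber. Finally $w^{-k}u^k \in F$ takes some value twice, which gives $u^r = w^r$.
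\end{proof}

\subsection{Length functions}

The functions $\srl$, $\stl$ and $\scl$ are the limits as $k \to \infty$ of $\frac1k$ times the least number of reflections, torsion elements or commutators whose product is $w^k$. For $\scl$, the limit is over those $k$ with $w^k \in [W,W]$. All three are homogeneous and invariant under conjugation. Reflection length is additive over direct products, and does not change on passing to a parabolic subgroup \cite[Lemmas~1.11 and~1.13]{FLM}. By \cite[Lemma~1.15]{FLM} and subadditivity,
\begin{equation}
\label{eq compare}
2\scl(w) \leq \stl(w) \leq \srl(w) \leq \rl(w^k)/k \qquad (k \geq 1).
\end{equation}

We use two further tools. The first is Dyer's theorem \cite{Dyer}: $\rl(w)$ is the least number of letters that must be deleted from a reduced word for $w$ to obtain a word for the identity. The second is the easy half of Bavard duality \cite[Chapter~2]{Calegari}: if $f \colon W \to \RR$ satisfies $|f(g) + f(h) - f(gh)| \leq \delta$ for all $g,h$, then
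\begin{equation}
\label{eq bavard}
\scl(w) \geq \frac{1}{4\delta} \lim_{k \to \infty} \frac{f(w^k)}{k}.
\end{equation}

\subsection{A question}

Our results leave the following open.

\begin{Qu}
\label{q uniform}
Is there a constant $c > 0$ such that $\srl$ takes no value in $(0,c)$, in any Coxeter group?
\end{Qu}

By Theorem \ref{thm sharp}, such a bound cannot be deduced from \eqref{eq compare}.

\section{Nested half-spaces}
\label{sec nested}

In this section and the next, $J \subseteq S$ is irreducible of indefinite type, $n = |J|$, and $u$ is a straight element with $\Pc(u) = W_J$.

Fix a reduced word $s_1 \cdots s_L$ for $u$, and extend it to $\ZZ$ by $s_{i+L} = s_i$. Every segment of this sequence is reduced, and any $L$ consecutive letters exhaust $J$. Define
\[ g_0 = 1, \qquad g_i = g_{i-1}s_i, \qquad \beta_i = g_{i-1}\alpha_{s_i}, \qquad H_i = H_{\beta_i} \qquad (i \in \ZZ). \]
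Then $g_{i+L} = ug_i$ and $\beta_{i+L} = u\beta_i$, and any $L$ consecutive $\beta_i$ span $V_J$. We have $g_j \in H_i$ if and only if $j \geq i$. For $i < j$, the half-spaces containing $g_j$ but not $g_i$ are exactly $H_{i+1}, \ldots, H_j$. It follows that for $i < j$, either $H_i$ crosses $H_j$, or $H_i \supsetneq H_j$. In both cases $B(\beta_i, \beta_j) > -1$.

The goal of this section is Theorem \ref{thm nested}, which says that crossings only occur within $5 \cdot 10^4 n$ periods.

\subsection{The imaginary cone}

Let $Q(p) = -B(p,p)$, and let
\[ K = \{ p \in V_J \mid p \geq 0 \text{ and } B(\alpha_s, p) \leq 0 \text{ for all } s \in J \}. \]
The set $W_J K$ is the \emph{imaginary cone} of $W_J$. For $p \in K$, the numbers $z_s = -B(\alpha_s, p)$ are non-negative for all $s \in S$. If $g = t_1 \cdots t_k$ is a reduced word in $S$, then
\begin{equation}
\label{eq orbit}
gp = p + 2 \sum_{i=1}^k z_{t_i} \, t_1 \cdots t_{i-1} \alpha_{t_i} \geq p.
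\end{equation}

\begin{Lem}
\label{lem margulis}
Let $p \in W_J K$ with $Q(p) > 0$. There is a parabolic subgroup $P$ of $W$ such that $V_P$ contains every root $\gamma$ with $|B(\gamma, p)| < 4^{-n}\sqrt{Q(p)}$, but contains no $W$-translate of $p$.
\end{Lem}

\begin{proof}
We may assume that $p \in K$. Let $\zeta$ be the maximum of $z_s$ over the support of $p$. We claim that $Q(p) = \sum_s p_s z_s \leq 16^n \zeta^2$.

Let $I$ be a connected component of the support. Let $e$ be a positive eigenvector of $A_I$, with eigenvalue $\rho$. Since $(Ap)_s = 2p_s + 2z_s$, we have
\[ (\rho - 2) \sum_{s \in I} e_s p_s = 2 \sum_{s \in I} e_s z_s. \]
If $\rho \leq 2$, then $z$ vanishes on $I$, so $I$ does not contribute to $Q(p)$. Otherwise $\rho \geq 2.006$, so $p_s \leq 334\zeta$ for some $s \in I$. For any adjacent $t, t' \in I$ we have $p_{t'} \leq (Ap)_t \leq 2p_t + 2\zeta$, that is, $p_{t'} + 2\zeta \leq 2(p_t + 2\zeta)$. Hence $p_t \leq 336 \cdot 2^{n-1}\zeta$ on $I$. So $Q(p) \leq 168\, n\, 2^n \zeta^2$, and the claim follows because $n \geq 3$.

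Choose $s$ in the support of $p$ with $z_s = \zeta$, and let $P = W_{S \setminus \{s\}}$. A root $\gamma \notin V_P$ has $|\gamma_s| \geq 1$, so $|B(\gamma, p)| = \sum_t |\gamma_t| z_t \geq \zeta$. By \eqref{eq orbit}, every translate of $p$ has positive $s$-coordinate.
\end{proof}

\begin{Lem}
\label{lem escape}
Let $p \in W_J K$ with $Q(p) > 0$. For every $i$, there is $t \in \{0, \ldots, n-1\}$ such that $|B(\beta_{i+tL}, p)| \geq 4^{-n}\sqrt{Q(p)}$.
\end{Lem}

\begin{proof}
Otherwise these $n$ roots lie in the subspace $V_P$ of Lemma \ref{lem margulis}. By the Cayley--Hamilton theorem on $V_J$, so do all the roots $u^t\beta_i$ with $t \in \ZZ$. The parabolic closure of the corresponding reflections is an infinite subgroup of $P \cap W_J$ normalised by $u$. Some power $u^k$ with $k \geq 1$ normalises one of its infinite irreducible components $R$. By Lemma \ref{lem facts}(3), the normaliser of $R$ in $W_J$ is parabolic and has $R$ as a component. It contains $\Pc(u^k) = W_J$, so $R = W_J$. Hence $p \in V_J \subseteq V_P$, a contradiction.
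\end{proof}

The next lemma is a case of a result of Fu \cite{Fu}.

\begin{Lem}
\label{lem difference}
If $H_i \supsetneq H_j$, then $p = \beta_j - \beta_i$ lies in $W_J K$, and $Q(p) = 2B(\beta_i,\beta_j) - 2$.
\end{Lem}

\begin{proof}
Consider the elements $g \in W_J$ for which $\gamma = -g\beta_i$ and $\gamma' = g\beta_j$ are both positive; one of them is $g_i^{-1}$. By Lemma \ref{lem facts}(2), we can choose $g$ minimising the height of $gp = \gamma + \gamma'$. Suppose that $B(\alpha_s, gp) > 0$ for some $s \in J$. Since $B(\gamma, gp) = B(\gamma', gp) = 1 - B(\beta_i,\beta_j) \leq 0$, the root $\alpha_s$ is neither $\gamma$ nor $\gamma'$. So $s\gamma$ and $s\gamma'$ are positive, and $sg$ contradicts minimality. Hence $gp \in K$.
\end{proof}

\subsection{A distant pair of walls}

From now on, let $m = 10^4 n$.

\begin{Prop}
\label{prop distant}
There are $1 \leq a < b \leq mL$ with $B(\beta_a, \beta_b) \geq 8 \cdot 16^{3n}$.
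\end{Prop}

\begin{proof}
Let $y \in V_J$ be a positive eigenvector of $A_J$, with eigenvalue $\rho \geq 2.006$. For $v \in V_J$ we have $-B(y,v) = (\rho/2 - 1)\sum_s y_s v_s$, and so $y \in K$. Set
\[ x_i = g_i y, \qquad c_i = -B(\alpha_{s_i}, y) > 0, \qquad \omega = c_1 + \cdots + c_L, \qquad T(k) = -B(y, u^k y). \]
Then $x_i - x_{i-1} = 2c_i\beta_i$. The number $B(\beta_i, x_j)$ is negative for $j < i$ and positive for $j \geq i$. Also $T(0) > 0$.

We first show that $T$ grows at a definite rate. The vector $u^{k+1}y$ is obtained from $u^k y$ by applying $s_L, \ldots, s_1$ in turn. No step decreases a coordinate, because the word for $u^{k+1}$ is reduced and $y \in K$. Each $s \in J$ is applied at some step, say to the vector $v$. Then \eqref{eq game} gives
\[ 2(u^{k+1}y)_s \geq (sv)_s + v_s = (Av)_s \geq (Au^k y)_s. \]
Multiplying by $y_s$ and summing over $J$, we obtain
\begin{equation}
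\label{eq growth}
T(k+1) \geq \tfrac{\rho}{2}\, T(k) \geq 1.003\, T(k) \qquad (k \geq 0).
\end{equation}

Next we compare $T$ with $\omega^2$. Let $p = x_{-nL} + x_{nL}$. By \eqref{eq orbit}, the orbit $W_J p$ consists of non-negative vectors, and the height attains a minimum on it. A minimiser lies in $K$, so $p \in W_J K$. Moreover $Q(p) = 2T(0) + 2T(2n) \geq 2T(2n)$. Applying Lemma \ref{lem escape} to each of $i = 1, \ldots, L$ gives
\begin{align*}
4^{-n}\omega\sqrt{2T(2n)} &\leq \sum_{i=1}^{nL} c_i |B(\beta_i, p)| \leq \sum_{i=1}^{nL} c_i \bigl( B(\beta_i, x_{nL}) - B(\beta_i, x_{-nL}) \bigr) \\
&= \tfrac12 B(x_{nL} - x_0,\, x_{nL} - x_{-nL}) = \tfrac12 \bigl( T(2n) - T(0) \bigr).
\end{align*}
Therefore $T(2n) \geq 8 \cdot 16^{-n}\omega^2$.

Finally, let $\kappa$ be the maximum of $B(\beta_i,\beta_j)$ over $1 \leq i,j \leq mL$. Then
\[ 2T(m) - 2T(0) = B(x_{mL} - x_0,\, x_{mL} - x_0) = 4\sum_{i,j=1}^{mL} c_i c_j B(\beta_i,\beta_j) \leq 4m^2\omega^2\kappa. \]
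By \eqref{eq growth}, $T(m) - T(0) \geq (1.003^{m-2n} - 1)\,T(2n)$, and $1.003^{m-2n} \geq e^{29n}$. Hence
\[ \kappa \geq \frac{4(e^{29n} - 1)}{10^8 n^2\, 16^n} \geq 8 \cdot 16^{3n}, \]
where the last inequality uses $16^4 < e^{12}$ and $n \geq 3$.
\end{proof}

\subsection{Thick pairs}

\begin{Def}
A pair $(H_a, H_b)$ is \emph{thick} if there are $i < j$ with $H_a \supseteq H_i \supsetneq H_j \supseteq H_b$ and $B(\beta_i,\beta_j) \geq 3 \cdot 16^n$.
\end{Def}

The next lemma plays the role of Caprace's results on grids of walls \cite{Caprace}.

\begin{Lem}
\label{lem thick}
Let $(H_a, H_b)$ be thick.
\begin{enumerate}
\item Given $k \in \ZZ$ and $n$ consecutive integers, one of these integers $t$ is such that $H_k$ does not cross both $u^tH_a$ and $u^tH_b$.
\item There is no $g \in W$ such that each of $gH_a, gH_b$ crosses each of $H_a, H_b$.
\end{enumerate}
\end{Lem}

\begin{proof}
Take $i,j$ as in the definition, and let $p = \beta_j - \beta_i$. By Lemma \ref{lem difference}, $p \in W_J K$ and $4^{-n}\sqrt{Q(p)} \geq 2$. A half-space that crosses two nested half-spaces crosses every half-space between them. So if $H_\gamma$ crosses $H_a$ and $H_b$, then $|B(\gamma,p)| < 2$. Now (1) follows from Lemma \ref{lem escape}, applied to the roots $u^{-t}\beta_k$.

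If $g$ is as in (2), then $gH_i$ and $gH_j$ also cross $H_a$ and $H_b$. So $g\beta_i$ and $g\beta_j$ lie in the subspace $V_P$ of Lemma \ref{lem margulis}. Then $gp \in V_P$, a contradiction.
\end{proof}

\begin{Thm}
\label{thm nested}
Let $M = 5 \cdot 10^4 n$. If $j - i \geq ML$, then $H_i \supsetneq H_j$. If $j - i \geq 3ML$, then $(H_i, H_j)$ is thick.
\end{Thm}

\begin{proof}
We first find a thick pair within a single $\langle u \rangle$-orbit. Take $a,b$ from Proposition \ref{prop distant} and let $p = \beta_b - \beta_a$, so that $4^{-n}\sqrt{Q(p)} \geq 3 \cdot 16^n + 1$. By Lemma \ref{lem escape}, there is $\tau$ with $m \leq \tau < m+n$ such that $c = b - \tau L$ satisfies $|B(\beta_c, p)| \geq 3 \cdot 16^n + 1$. As $c < a < b$, both $B(\beta_c,\beta_a)$ and $B(\beta_c,\beta_b)$ exceed $-1$. So one of them exceeds $3 \cdot 16^n$, and in either case $(H_c,H_b)$ is thick. Writing $X_t = H_{c+tL}$, all the pairs $(X_t, X_{t+\tau})$ are thick.

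Let $t > \tau$. By Lemma \ref{lem thick}(2), one of $X_0, X_\tau$ does not cross one of $X_t, X_{t+\tau}$, and therefore contains it. Thus $X_0 \supsetneq X_{t+\tau}$. We conclude that
\begin{equation}
\label{eq one orbit}
X_t \supsetneq X_{t'} \qquad \text{whenever } t' - t > 2\tau.
\end{equation}

Now let $j - i \geq ML$. Let $t_0$ be minimal with $c + t_0L > i$, and $t_1$ maximal with $c + t_1L < j$. Then $t_1 - t_0 \geq M - 2$. By Lemma \ref{lem thick}(1), there is $t \in [t_0,\, t_0+n-1]$ such that $H_i$ contains $X_t$ or $X_{t+\tau}$, and so $H_i \supsetneq X_{t+\tau}$. In the same way, there is $t' \in [t_1-\tau-n+1,\, t_1-\tau]$ with $X_{t'} \supsetneq H_j$. Since
\[ t' - (t+\tau) \geq M - 2\tau - 2n > 2\tau, \]
\eqref{eq one orbit} gives $H_i \supsetneq H_j$.

If $j - i \geq 3ML$, then some pair $(X_t, X_{t+\tau})$ has both indices in $[i+ML,\, j-ML]$. It is nested between $H_i$ and $H_j$, so $(H_i,H_j)$ is thick.
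\end{proof}

\section{The gap for stable commutator length}
\label{sec scl}

We keep the notation of Section \ref{sec nested}, and set $D = ML$ and $E = 12D$. The pair $(H_0, H_E)$ is thick, and $nL \leq D$.

\subsection{Reversed pairs}

We show that this one pair detects chirality.

\begin{Prop}
\label{prop reversed}
Suppose that $hH_0 = H_q^c$ and $hH_E = H_r^c$ for some $h \in W$ and $q, r \in \ZZ$. Then $u$ is achiral in $W_J$.
\end{Prop}

\begin{proof}
For half-spaces $X \supseteq Y$, let $d(X,Y)$ be the number of half-spaces $Z$ with $X \supseteq Z \supseteq Y$. A half-space between $H_i$ and $H_j$ contains $g_j$ but not $g_{i-1}$, so it is $H_k$ for some $i \leq k \leq j$. By Theorem \ref{thm nested}, whenever $H_i \supseteq H_j$ we have
\begin{equation}
\label{eq d bounds}
j - i + 1 - 2D \leq d(H_i,H_j) \leq j - i + 1.
\end{equation}
If $j - i \geq 2D$, then no $H_k$ crosses both $H_i$ and $H_j$. In that case $d(H_i,H_j)$ equals $j-i+1$, minus the number of $k > i$ with $H_k$ crossing $H_i$, minus the number of $k < j$ with $H_k$ crossing $H_j$. These two numbers are $L$-periodic in $i$ and $j$ respectively, so
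\begin{equation}
\label{eq d shift}
d(H_{i-L},H_j) = d(H_i,H_{j+L}) = d(H_i,H_j) + L \qquad (j - i \geq 2D).
\end{equation}

Put $H'_i = h^{-1}H_{q-i}^c$ and $u' = h^{-1}u^{-1}h$, so that $u'H'_i = H'_{i+L}$. The sequence $(H'_i)$ also satisfies the first assertion of Theorem \ref{thm nested} and everything in the previous paragraph. We have $H'_0 = H_0$ and $H'_{q-r} = H_E$. Computing $d(H_0,H_E)$ in both sequences, \eqref{eq d bounds} gives $q - r \geq 10D$.

Let $\cI_k$ be the finite set of half-spaces $X$ with $H_0 \supseteq X \supseteq H_E$ and $d(H_0,X) = k$. For $2D < k \leq 7D$ we have
\[ \cI_k = \{ H_i \mid i \geq 2D,\ d(H_0,H_i) = k \} = \{ H'_i \mid i \geq 2D,\ d(H'_0,H'_i) = k \}. \]
Indeed, in either sequence \eqref{eq d bounds} forces $2D \leq k - 1 \leq i < 9D$, and for $i$ in this range the $i$-th term lies between $H_0$ and $H_E$. Together with \eqref{eq d shift}, this gives
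\[ u\,\cI_k = \cI_{k+L} = u'\,\cI_k \qquad (2D < k \leq 6D). \]
Let $v = u^{-1}u'$ and $v_t = u^{-t}vu^t$. Since $nL \leq D$, the elements $v_0, \ldots, v_n$ all preserve the finite set $\cI = \bigcup_{2D < k \leq 5D} \cI_k$.

By \eqref{eq d bounds}, $\cI$ contains $H_i$ for $4D \leq i < 5D$, so its roots span $V_J$. Each member of $\cI$ is also some $H'_j$, so $h$ maps these roots into $V_J$. Thus $h$ normalises $W_J$. By Lemma \ref{lem facts}(3), $u'$ is a conjugate of $u^{-1}$ within $W_J$. In particular $v_0, \ldots, v_n$ lie in $W_J$. They permute a finite spanning set of $V_J$, so they generate a finite group.

The groups $R_t = \Pc(v_0, \ldots, v_t)$, for $0 \leq t \leq n$, form an increasing chain of finite parabolic subgroups of $W_J$. All have rank less than $n$, so $R_t = R_{t+1}$ for some $t < n$. Then $u^{-1}R_tu \subseteq R_{t+1} = R_t$, so $u$ normalises $R_t$. As $u' = uv$ with $v \in R_t$, all the elements $u^{-k}u'^k$ lie in the finite group $R_t$. Two of them coincide, so $u^k = u'^k$ for some $k \geq 1$.
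\end{proof}

\subsection{A counting quasimorphism}

A \emph{chain} of length $k$ is a sequence of $W$-translates $(X_j, X'_j)$ of the pair $(H_0,H_E)$ with
\[ X_1 \supsetneq X'_1 \supseteq X_2 \supsetneq X'_2 \supseteq \cdots \supseteq X_k \supsetneq X'_k. \]
For non-empty $U, U' \subseteq W$, let $c(U,U')$ be the maximal length of a chain with $U \cap X_1 = \emptyset$ and $U' \subseteq X'_k$, or $0$ if there is none. This is finite and $W$-invariant. We omit braces for singletons, and define
\[ f(g) = c(1,g) - c(g,1). \]

\begin{Lem}
\label{lem defect}
For all $g,h \in W$, we have $|f(g) + f(h) - f(gh)| \leq 9$.
\end{Lem}

\begin{proof}
We claim that for all $x,y,z \in W$,
\begin{equation}
\label{eq median}
-2 \leq c(x,y) - c(x,\{y,z\}) - c(\{x,z\},y) \leq 1.
\end{equation}
In a chain from $x$ to $y$, the pairs with $z \in X'_j$ form an initial segment, and those with $z \notin X_j$ form a final segment. At most one pair is left over. This gives the upper bound.

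For the lower bound, take longest chains from $x$ to $\{y,z\}$ and from $\{x,z\}$ to $y$. We may assume that both are non-empty. Let $(X,X')$ be the last pair of the first chain, and $(Y,Y')$ the first pair of the second. By Lemma \ref{lem thick}(2), some $X'' \in \{X,X'\}$ does not cross some $Y'' \in \{Y,Y'\}$. Now $x$ lies in neither of $X'', Y''$, while $y$ lies in both, and $z$ lies only in $X''$. Hence $X \supseteq X'' \supseteq Y'' \supseteq Y'$. After discarding these two pairs, the two chains concatenate to a chain from $x$ to $y$. This proves \eqref{eq median}.

For $(x,y,z) = (1,g,gh)$, the quantity $f(g) + f(h) - f(gh)$ equals
\[ c(x,y) + c(y,z) + c(z,x) - c(y,x) - c(z,y) - c(x,z). \]
Apply \eqref{eq median} to each of the six terms. The main terms cancel, and the errors add up to at most $3 \cdot 1 + 3 \cdot 2$ in absolute value.
\end{proof}

\begin{Thm}
\label{thm scl}
Let $w = w_J w'$, where $\Pc(w_J) = W_J$ and $w' \in W_{J^\perp}$. If $w_J$ is chiral in $W_J$, then $\scl_W(w) \geq 10^{-8}/n$.
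\end{Thm}

\begin{proof}
By Lemma \ref{lem straighten}, after conjugating by an element of $W_J$, we can choose the straight element $u$ so that $u^r = w_J^r$ for some $r \geq 1$. Then $u$ is chiral in $W_J$. Let $k$ be a positive multiple of $r$. The half-spaces containing $w^k = u^k w'^k$ but not $1$ are $H_1, \ldots, H_{kL}$, together with some half-spaces whose roots lie in $V_{J^\perp}$.

The pairs $(H_{jE}, H_{(j+1)E})$ with $1 \leq j \leq kL/E - 1$ form a chain, so $c(1,w^k) \geq k/(12M) - 2$.

Suppose that $c(w^k,1) > 0$. Then for some $h \in W$, both $hH_0^c$ and $hH_E^c$ occur in the above list. Their roots are not orthogonal, so they lie both in $V_J$ or both in $V_{J^\perp}$. The first case contradicts Proposition \ref{prop reversed}. In the second case, $hH_0$ and $hH_E$ cross $H_0$ and $H_E$, which contradicts Lemma \ref{lem thick}(2). So $c(w^k,1) = 0$.

By Lemma \ref{lem defect} and \eqref{eq bavard},
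\[ \scl_W(w) \geq \frac{1}{36 \cdot 12M} > \frac{10^{-8}}{n}. \qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm main}]
After conjugating, we may assume that $\Pc(w)$ is a standard parabolic subgroup. If the condition in (1) fails for $P_i$, then $w_i$ is chiral in $P_i$ by Lemma \ref{lem FLM}. So (2) follows from Theorem \ref{thm scl} and \eqref{eq compare}.

Suppose that the condition holds, and let $n_i$ be the rank of $P_i$. Reflection length is at most the rank in a finite Coxeter group \cite{Carter}, and at most twice the rank in an affine one \cite{MP}. If $P_i$ is of indefinite type, then $w_i^k$ is the product of an element of a finite parabolic subgroup and the $k$-th power of the straight part. That power is again a product of two involutions. Each of these three factors lies in a finite parabolic subgroup of $P_i$, so $\rl(w_i^k) \leq 3n_i$. Summing over $i$ gives $\rl(w^k) \leq 3n$, and then $\scl(w) = 0$ by \eqref{eq compare}.
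\end{proof}

\begin{proof}[Proof of Corollary \ref{cor parabolic}]
The first assertion is immediate from Theorem \ref{thm main}. The second follows because $\srl_W(w) = \srl_{W'}(w)$.
\end{proof}

\subsection{Optimality}

\begin{proof}[Proof of Theorem \ref{thm sharp}]
Number the generators $t_1, \ldots, t_n$ along the cycle. Set
\[ a = t_1t_3 \cdots t_{n-2}, \qquad b = t_2t_4 \cdots t_{n-1}, \qquad s = t_n, \qquad c = ab, \qquad w = cs. \]
Both $a$ and $b$ are involutions, being products of commuting generators. As the Coxeter graph is not bipartite, $\rl$ is unbounded on the powers of the Coxeter element $w$ \cite[Theorem~B]{FLM}. So $\scl(w) > 0$ by Theorem \ref{thm main}.

Let $k = \lfloor (n-2)/4 \rfloor \geq (n-5)/4$, and let $N_j$ be the ball of radius $j$ around $s$ in the Coxeter graph. There is a generator $t \notin N_{2k}$. Delete it from the word for $c$ to obtain $c'$, and put $w' = c's$. Conjugation by $a$ or $b$ sends $W_{N_j}$ into $W_{N_{j+1}}$, and only the factors that lie in $N_{j+1}$ affect the result. Hence $c^jsc^{-j} = c'^jsc'^{-j}$ for $j \leq k$, and so
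\[ w^kc^{-k} = \prod_{j=1}^k c^jsc^{-j} = \prod_{j=1}^k c'^jsc'^{-j} = w'^kc'^{-k}. \]
The elements $c$ and $c'$ are products of two involutions. So is $w'$, because it is a Coxeter element of a path, and all Coxeter elements of a tree are conjugate to a bipartite one. This property passes to powers, so $w^k = w'^kc'^{-k}c^k$ is a product of six involutions. Therefore $\stl(w) \leq 6/k \leq 24/(n-5)$.
\end{proof}

\section{Right angled Coxeter groups}
\label{sec racg}

In this section $W$ is \emph{right angled}, meaning that $m_{st} \in \{2,\infty\}$ for all $s \neq t$. We study how the letters of a trivial word cancel in pairs. A related count gives the genus bounds for right angled Artin groups in \cite{FST}.

Reflection length is additive over products, restricts to parabolic subgroups, and is bounded in finite and affine type. So by Lemma \ref{lem straighten}, it suffices to prove Theorem \ref{thm racg} for a straight element $u$ with $\Pc(u) = W$ irreducible of indefinite type. Define $L$, $s_i$ and $g_i$ as in Section \ref{sec nested}.

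We call integers \emph{positions}, and call $i$ an \emph{$s$-position} if $s_i = s$. Two positions are \emph{dependent} if their letters are equal or do not commute. Let $\preceq$ be the partial order generated by the dependent pairs $i < j$. It is invariant under translation by $L$. We write $[i,j]_\preceq = \{ l \mid i \preceq l \preceq j \}$.

Fix $k \geq 1$ and let $N = \rl(u^k)$. By Dyer's theorem, we can delete $N$ positions from $\{1, \ldots, kL\}$ so that the remaining word is trivial. By Tits' solution to the word problem \cite[\S 3.4]{Davis}, this word can be emptied by repeatedly cancelling two equal letters, such that all letters between them are different from them and commute with them. This matches the undeleted positions in pairs $\{i, \pi(i)\}$ with equal letters. Viewed as arcs, \emph{two pairs with dependent endpoints never interleave}.

\begin{Lem}
\label{lem arc}
If $i < \pi(i)$, then $[i,\pi(i)]_\preceq$ contains a deleted position.
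\end{Lem}

\begin{proof}
The word for $u^k$ is reduced, so some position $l$ between $i$ and $\pi(i)$ has a letter that does not commute with $s_i$. Then $l \in [i,\pi(i)]_\preceq$. If $l$ is not deleted, then $\pi(l)$ also lies between $i$ and $\pi(i)$, and hence in $[i,\pi(i)]_\preceq$. We conclude by induction on $\pi(i) - i$.
\end{proof}

For $s \in S$, let $\Lambda(s)$ be the set of letters that occur in some interval $[i,i+L]_\preceq$ with $s_i = s$. It contains $s$. Call an $s$-position $i$ \emph{regular} if $i$ and the next $s$-position $i^+$ are both matched, not with each other, and $\pi(i^+)$ is the $s$-position immediately before $\pi(i)$.

\begin{Lem}
\label{lem regular}
Let $N_s$ be the number of deleted positions with letter in $\Lambda(s)$. Then at most $5N_s$ of the $s$-positions in $\{1, \ldots, kL\}$ are irregular.
\end{Lem}

\begin{proof}
Place these $s$-positions in order on the boundary of a disc, with a base point between the last and the first. They cut the circle into \emph{segments}. Mark the base point and the deleted $s$-positions, and draw the matched pairs as disjoint chords. Form a tree whose vertices are the regions of the disc and the marked points. Two regions are joined if they share a chord, and each marked point is joined to its region. A region of degree $d$ contains exactly $d$ segments.

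A leaf is either a marked point, or a region cut off by a chord between consecutive $s$-positions. By Lemma \ref{lem arc}, such a chord encloses a deleted position with letter in $\Lambda(s) \setminus \{s\}$, and different such chords enclose different positions. So the number $\lambda$ of leaves is at most $N_s + 1$.

The segment starting at an irregular position cannot lie in a region of degree $2$ bounded by two chords. The other regions of degree at most $2$ contain at most $2\lambda$ segments. The regions of degree at least $3$ contain at most $3(\lambda - 2)$ segments. The total is at most $5N_s$.
\end{proof}

\begin{Prop}
\label{prop racg}
If $k \geq 14(6N+1)$, then $u$ is conjugate to $u^{-1}$.
\end{Prop}

\begin{proof}
Choose a maximal subset $S_0 \subseteq S$ such that the sets $\Lambda(p)$, for $p \in S_0$, are pairwise disjoint. By Lemma \ref{lem regular}, at most $6N$ positions are deleted, or are irregular with letter in $S_0$. So there is a block $(o-6L,\, o+8L]$ of $14$ consecutive periods that contains no such position.

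For $p \in S_0$, choose a $p$-position $x \in (o-6L,\, o-5L]$ for which $I_p = [x,\, x+13L]_\preceq$ has the largest cardinality. By periodicity, this is the maximum over all $p$-positions. The set $I_p$ lies in the block. We claim that $\pi$ maps $I_p$ onto an interval for $\preceq$, reversing the order.

By Lemma \ref{lem arc}, no two elements of $I_p$ are matched with each other. Let $i < j$ be dependent elements of $I_p$. Neither $\pi(i)$ nor $\pi(j)$ lies between $i$ and $j$, since it would then belong to $I_p$. As the two arcs do not interleave,
\[ \pi(i) > i \implies j < \pi(j) < \pi(i), \qquad \pi(j) < j \implies \pi(j) < \pi(i) < i. \]
By regularity, $\pi(x+13L) = \pi(x) - 13L$. Hence $\pi(x) > x$ or $\pi(x+13L) < x+13L$. In the first case, the first implication propagates upwards from $x$ through all of $I_p$. In the second case, the second implication propagates downwards from $x + 13L$. Either way $\pi$ reverses $\preceq$ on $I_p$, so it injects $I_p$ into $[\pi(x)-13L,\, \pi(x)]_\preceq$. By the choice of $x$, this injection is onto. This proves the claim. In particular, for each letter $s$, consecutive $s$-positions in $I_p$ are sent to consecutive $s$-positions.

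Next we show that these intervals cover the two middle periods $C = (o,\, o+2L]$. Suppose that $t \in \Lambda(s)$, so that $i \preceq l \preceq i+L$ for some $s$-position $i$ and some $t$-position $l$. Translating this relation, we see that every $s$-position has a $t$-position below it and one above it for $\preceq$, each within distance $2L$. The same holds with $s$ and $t$ exchanged. Now given $s \in S$, maximality provides $p \in S_0$ with $\Lambda(s) \cap \Lambda(p) \neq \emptyset$. A position whose letter equals $s$, or does not commute with $s$, therefore has $p$-positions below and above it at distance less than $5L$. So all such positions in $C$ belong to $I_p$.

It follows that $\pi$ reverses every dependent pair in $C$, and sends consecutive $s$-positions in $C$ to consecutive $s$-positions. Thus $\pi(i+L) = \pi(i) - L$ whenever $i, i+L \in C$. So $\pi|_C$ extends to a letter-preserving bijection $\nu$ of $\ZZ$ with $\nu(i+L) = \nu(i) - L$. The order $\preceq$ is generated by the dependent pairs at distance at most $L$, and each of these has a translate in $C$. Hence $\nu$ reverses all dependent pairs.

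Let $\Delta \subseteq \ZZ$ be downward closed for $\preceq$, and differ from $\{ i \leq 0 \}$ by a finite set. For $j$ sufficiently negative, let $g(\Delta)$ be $g_j$ multiplied by the letters $s_i$ with $i \in \Delta$ and $i > j$, in increasing order. Then $g(\Delta + L) = u\,g(\Delta)$. Moreover, the letters may be multiplied in any order compatible with $\preceq$. Now take $\Delta = \nu(\{ i > L \})$. The set $\Delta + L$ is obtained from $\Delta$ by adding $\nu(L), \ldots, \nu(1)$, in this order. Therefore
\[ u\,g(\Delta) = g(\Delta)\,s_L \cdots s_1 = g(\Delta)\,u^{-1}. \qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm racg}]
If $\srl(u) > 0$, then $u$ is chiral by Lemma \ref{lem FLM}. By Proposition \ref{prop racg}, $k < 84\rl(u^k) + 14$ for every $k \geq 1$. Hence $\srl(u) \geq 1/84$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BBF} M. Bestvina, K. Bromberg and K. Fujiwara, \emph{Stable commutator length on mapping class groups}, Ann. Inst. Fourier \textbf{66} (2016).

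\bibitem{BGKM} M. Brandenbursky, \'S. Gal, J. K\k{e}dra and M. Marcinkowski, \emph{The cancellation norm and the geometry of bi-invariant word metrics}, Glasg. Math. J. \textbf{58} (2016).

\bibitem{Brink} B. Brink, \emph{The set of dominance-minimal roots}, J. Algebra \textbf{206} (1998).

\bibitem{BH} B. Brink and R. Howlett, \emph{A finiteness property and an automatic structure for Coxeter groups}, Math. Ann. \textbf{296} (1993).

\bibitem{Calegari} D. Calegari, \emph{scl}, MSJ Memoirs 20, 2009.

\bibitem{CalFuj} D. Calegari and K. Fujiwara, \emph{Stable commutator length in word-hyperbolic groups}, Groups Geom. Dyn. \textbf{4} (2010).

\bibitem{Caprace} P.-E. Caprace, \emph{Conjugacy of $2$-spherical subgroups of Coxeter groups and parallel walls}, Algebr. Geom. Topol. \textbf{6} (2006).

\bibitem{CapFuj} P.-E. Caprace and K. Fujiwara, \emph{Rank-one isometries of buildings and quasi-morphisms of Kac--Moody groups}, Geom. Funct. Anal. \textbf{19} (2010).

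\bibitem{Carter} R. Carter, \emph{Conjugacy classes in the Weyl group}, Compositio Math. \textbf{25} (1972).

\bibitem{CCT} C. Cashen, M. Chu and J. Tao, \emph{Hyperbolic models and stability recognition for Coxeter groups}, arXiv:2608.17036.

\bibitem{CH} L. Chen and N. Heuer, \emph{Stable commutator length in right-angled Artin and Coxeter groups}, arXiv:2012.04088.

\bibitem{CH26} L. Chen and N. Heuer, \emph{Uniform spectral gap of scl in $2$-orbifolds}, arXiv:2604.21059.

\bibitem{Davis} M. Davis, \emph{The geometry and topology of Coxeter groups}, Princeton University Press, 2008.

\bibitem{Deodhar} V. Deodhar, \emph{On the root system of a Coxeter group}, Comm. Algebra \textbf{10} (1982).

\bibitem{DP} B. Drake and E. Peters, \emph{An upper bound for reflection length in Coxeter groups}, J. Algebraic Combin. \textbf{54} (2021).

\bibitem{Duszenko} K. Duszenko, \emph{Reflection length in non-affine Coxeter groups}, Bull. Lond. Math. Soc. \textbf{44} (2012).

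\bibitem{Dyer} M. Dyer, \emph{On minimal lengths of expressions of Coxeter group elements as products of reflections}, Proc. Amer. Math. Soc. \textbf{129} (2001).

\bibitem{FFT} T. Fern\'os, M. Forester and J. Tao, \emph{Effective quasimorphisms on right-angled Artin groups}, arXiv:1602.05637.

\bibitem{FST} M. Forester, I. Soroko and J. Tao, \emph{Genus bounds in right-angled Artin groups}, arXiv:1710.10542.

\bibitem{FLM} F. Fournier-Facio, M. Lotz and T. Marquis, \emph{Stable reflection length in Coxeter groups}, arXiv:2504.00229.

\bibitem{Fu} X. Fu, \emph{Coxeter groups, imaginary cones and dominance}, Pacific J. Math. \textbf{262} (2013).

\bibitem{HLR} C. Hohlweg, J.-P. Labb\'e and V. Ripoll, \emph{Asymptotical behaviour of roots of infinite Coxeter groups}, Canad. J. Math. \textbf{66} (2014).

\bibitem{Krammer} D. Krammer, \emph{The conjugacy problem for Coxeter groups}, Groups Geom. Dyn. \textbf{3} (2009).

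\bibitem{Lotz} M. Lotz, \emph{Powers of Coxeter elements with unbounded reflection length}, arXiv:2406.05218.

\bibitem{Marquis} T. Marquis, \emph{Structure of conjugacy classes in Coxeter groups}, Ast\'erisque (2025).

\bibitem{MP} J. McCammond and T. K. Petersen, \emph{Bounding reflection length in an affine Coxeter group}, J. Algebraic Combin. \textbf{34} (2011).

\bibitem{McMullen} C. McMullen, \emph{Coxeter groups, Salem numbers and the Hilbert metric}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{95} (2002).

\bibitem{Noskov} G. Noskov, \emph{Asymptotic behavior of word metrics on Coxeter groups}, Doc. Math. \textbf{16} (2011).

\end{thebibliography}

\end{document}
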